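\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\twr{\mbox{\rm twr}}
\newcommand{\F}{\mathbb{F}}

\title{Beating the random coloring for diagonal hypergraph Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a new lower bound for the classical two-color Ramsey number $r_3(n,n)$. The random coloring argument of Erd\H os from 1947 yields $r_3(n,n)\ge 2^{(1/6-o(1))n^2}$. We prove that $r_3(n,n)>2^{0.173n^2}$ for all large $n$, which is larger by a factor of $2^{\Omega(n^2)}$. To our knowledge, this is the first improvement of the leading term of the exponent. It carries over to $r_k(n,n)$ for every $k\ge 4$. Our coloring avoids red cliques by a rank argument over $\F_2$. It avoids blue cliques with high probability, although their expected number is exponentially large.
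\end{abstract}

\section{Introduction}

Given a red/blue coloring of the $k$-element subsets of a set $V$, call $K\subset V$ a \emph{red clique} if all of its $k$-element subsets are red, and define \emph{blue cliques} in the same way. The \emph{Ramsey number} $r_k(s,n)$ is the least $N$ for which every such coloring with $|V|=N$ has a red clique of size $s$ or a blue clique of size $n$.

The off-diagonal case, where $s$ is fixed, has seen much recent progress. Mubayi and Suk~\cite{MS} proved the first superexponential lower bound for $r_4(5,n)$. Du, Hu, Liu and Wang~\cite{DHLW} have now proved a double exponential one (see also~\cite{FLLN}), and so the tower growth rate of every off-diagonal Ramsey number is known. In the diagonal case $s=n$, the best lower bounds still come from coloring triples independently at random and then stepping up.

In this paper we construct a better coloring of triples. In Section~\ref{diag}, we describe the problem and state our bounds for $r_k(n,n)$. In Section~\ref{links}, we give a coloring that matches the random one on the diagonal and loses very little when the forbidden red clique is made smaller. In Section~\ref{product}, we combine two such colorings to prove the main theorem.

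Logarithms are taken in base 2, and we write $x_+=\max\{x,0\}$. All constants implicit in $O(\cdot)$ are absolute.

\section{A new lower bound for $r_k(n,n)$}\label{diag}

Color each triple of an $N$-element set red or blue by a fair coin. The expected number of monochromatic cliques of size $n$ is $2\binom Nn2^{-\binom n3}$, and so the argument of Erd\H os~\cite{E47} gives
\begin{equation}\label{random}
r_3(n,n)\ge 2^{(1/6-o(1))n^2}.
\end{equation}
Deleting vertices or applying the local lemma affects only the lower order terms of the exponent. In the other direction, Erd\H os and Rado~\cite{ER} proved a double exponential upper bound, which Conlon, Fox and Sudakov~\cite{CFS} sharpened to $\log\log r_3(n,n)\le (2+o(1))n$. Closing this gap is one of the central problems of Ramsey theory.

\begin{conjecture}{\bf (Erd\H os-Hajnal-Rado~\cite{EHR})}\label{conj}
There is a constant $c>0$ such that $r_3(n,n)\ge 2^{2^{cn}}$ for all large $n$.
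\end{conjecture}

As far as we know, (\ref{random}) has not previously been proved with any constant larger than $1/6$. The corresponding task for graphs, to improve the constant in $r_2(n,n)\ge 2^{(1/2+o(1))n}$, is a well-known open problem. Recent work of Ma, Shen and Xie~\cite{MSX} and of Brada\v c~\cite{Br} improves exponentially on the random graph away from the diagonal. Here we beat the random coloring of triples on the diagonal itself.

\begin{theorem}\label{main}
For all sufficiently large $n$, we have
$$r_3(n,n)>2^{0.173\,n^2}.$$
\end{theorem}

The exponent is still quadratic, so Theorem~\ref{main} falls well short of Conjecture~\ref{conj}. It remains open whether $n^{-2}\log r_3(n,n)$ is unbounded.

Let $\twr_1(x)=x$ and $\twr_{i+1}(x)=2^{\twr_i(x)}$. For $k\ge4$, stepping up from (\ref{random}) gives $r_k(n,n)\ge \twr_{k-1}((1/24-o(1))n^2)$. Since $1/24<0.042$, the following improves this bound in every uniformity.

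\begin{corollary}\label{higher}
Fix $k\ge4$. For all sufficiently large $n$, we have $r_k(n,n)>\twr_{k-1}(0.043\,n^2)$.
\end{corollary}

\begin{proof}
We use two forms of the stepping-up lemma. Erd\H os and Hajnal (see~\cite{GRS}) showed that $r_3(m,m)>N$ implies $r_4(2m-1,2m-1)>2^N$. Conlon, Fox and Sudakov~\cite{CFS13} showed that for $j\ge4$, $r_j(m,m)>N$ implies $r_{j+1}(m+3,m+3)>2^N$. Set $m=\lfloor (n-3k)/2\rfloor$, so that $2m-1+3(k-4)\le n$. Starting from Theorem~\ref{main}, apply the first form once and the second form $k-4$ times. This gives $r_k(n,n)>\twr_{k-1}(0.173\,m^2)$, and $0.173/4>0.043$.
\end{proof}

\section{A lower bound for $r_3(s,n)$ near the diagonal}\label{links}

Our building block combines two known ideas. Conlon, Fox and Sudakov~\cite{CFS} gave the pairs of an ordered set random labels from an auxiliary graph, and colored a triple $u<v<w$ according to whether the labels of $uv$ and $uw$ are adjacent; see also Fox and He~\cite{FH}. For the labels we take pairs of vectors over $\F_2$. This choice, along with the rank and counting arguments in Lemma~\ref{rank}, is adapted from the work of Brada\v c~\cite{Br} on graph Ramsey numbers. Mulrenin and Pohoata~\cite{MP} have already used a planar version of his construction to label pairs, for off-diagonal hypergraph problems.

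For an integer $d\ge1$, let
$$\Omega_d=\{(x,y)\in\F_2^d\times\F_2^d:\ x\cdot y=1\}.$$
A sequence $(x_1,y_1),\ldots,(x_m,y_m)$ of elements of $\Omega_d$, with repetitions allowed, is \emph{red} if $x_i\cdot y_j=0$ for all $i<j$. It is \emph{blue} if $x_i\cdot y_j=1$ for all $i<j$. Thus a sequence of length two has exactly one color, and shorter sequences have both. Let $P_d(m)$ be the probability that $m$ independent uniform elements of $\Omega_d$ form a blue sequence. For real $d,m\ge0$, set
$$c_d(m)=\frac{m^2-(m-d)_+^2}{2}\qquad\hbox{and}\qquad C_d(m)=\int_0^m c_d(x)\,dx=\frac{m^3-(m-d)_+^3}{6}.$$

\begin{lemma}\label{rank}
Every red sequence in $\Omega_d$ has length at most $d$. Moreover, for every integer $m\ge0$,
$$P_d(m)\le 2^{3m-c_d(m)}.$$
\end{lemma}

\begin{proof}
For a red sequence of length $m$, the $m\times m$ matrix $(x_i\cdot y_j)$ is triangular with ones on the diagonal. Its rank is therefore $m$, and so $m\le d$.

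In a blue sequence we have $x_i\cdot y_j=1$ for all $i\le j$. Let $J$ be the set of indices $j$ such that $x_j$ is not in the span of $x_1,\ldots,x_{j-1}$, and let $\mu=\min\{m,d\}$. Then $|J|\le\mu$, and the span of $x_1,\ldots,x_j$ has dimension $\rho_j=|J\cap\{1,\ldots,j\}|$.

Fix $J$ and choose the terms of the sequence in order. There are at most $2^d$ choices for $x_j$ if $j\in J$, and at most $2^{\rho_j}$ otherwise. The vector $y_j$ must then satisfy a linear system of rank $\rho_j$, which leaves at most $2^{d-\rho_j}$ choices. Hence the logarithm of the number of blue sequences with this set $J$ is at most
$$dm+\sum_{\rho=1}^{|J|}(d-\rho)\le dm+\sum_{\rho=1}^{\mu}(d-\rho)\le dm+d\mu-\frac{\mu^2}{2}=2dm-c_d(m).$$
There are at most $2^m$ sets $J$, and $|\Omega_d|=(2^d-1)2^{d-1}\ge 2^{2d-2}$. The bound on $P_d(m)$ follows.
\end{proof}

We now define a random coloring $\chi_d$ of the triples of $[N]=\{1,\ldots,N\}$. Choose a label $\psi(a,b)\in\Omega_d$ for each pair $a<b$, uniformly and independently. For $a<b<c$, let $\chi_d(a,b,c)$ be the color of the sequence $\psi(a,b),\psi(a,c)$.

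\begin{lemma}\label{onelevel}
The coloring $\chi_d$ has no red clique of size $d+2$. A given set of $t$ vertices is a blue clique with probability at most $2^{2t^2-C_d(t)}$.
\end{lemma}

\begin{proof}
The vertices $a_1<\cdots<a_t$ form a red (blue) clique if and only if, for each $i$, the sequence $\psi(a_i,a_{i+1}),\ldots,\psi(a_i,a_t)$ is red (blue). In the red case, Lemma~\ref{rank} applied with $i=1$ gives $t-1\le d$.

The $t$ sequences are independent, so the probability of a blue clique is $\prod_{m=0}^{t-1}P_d(m)$. Since $c_d$ is nondecreasing,
$$\sum_{m=0}^{t-1}c_d(m)\ge C_d(t)-c_d(t)\ge C_d(t)-\frac{t^2}{2}.$$
As $\sum_{m=0}^{t-1}3m\le 3t^2/2$, the second statement follows from Lemma~\ref{rank}.
\end{proof}

\begin{theorem}\label{near}
For all $3\le s\le n$, we have
$$\log r_3(s,n)>\frac{n^3-(n-s)^3}{6n}-3n.$$
\end{theorem}

\begin{proof}
Take $d=s-2$ and $N=\lfloor 2^{C_s(n)/n-3n}\rfloor$. Since $C_{s-2}(n)\ge C_s(n)-n^2$, Lemma~\ref{onelevel} shows that the expected number of blue cliques of size $n$ in $\chi_d$ is at most $1/n!<1$. There is no red clique of size $s$.
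\end{proof}

For $s=n$, this only recovers (\ref{random}). For $s=(1-\delta)n$, however, the leading term is $(1-\delta^3)n^2/6$, whereas the first moment bound for independently colored triples loses an amount of order $\delta n^2$. So we can set aside $\delta n$ vertices of the red clique at very little cost, and use them for a second level of the construction.

\section{A coloring with two levels}\label{product}

Let us first explain where the gain comes from. We split the vertex set into $N_1$ ordered blocks of size $N_2$. A triple meeting exactly two blocks is colored according to which of them contains two of its vertices. This is the familiar comparison of $\delta_1$ with $\delta_2$ from the stepping-up lemma (see~\cite{GRS}), and it forces a blue clique to have just one vertex in each block that it meets, apart from the first.

The new point concerns triples $u<v<w$ that meet three blocks. Their color will depend on \emph{the vertex $u$, but only on the blocks of $v$ and $w$}. The dependence on $u$ means that the vertices of a blue clique in its first block must satisfy independent conditions. In a later block, the $N_2$ choices of a vertex can only help with those triples in which that vertex comes first. Near the end of the clique there are few such triples, and most of this freedom is wasted. We exploit the waste by taking a union bound over blocks instead of vertices.

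\medskip

\noindent\emph{Proof of Theorem~\ref{main}.} Let $n$ be large, and set
$$\alpha=0.1218,\qquad \beta=0.0512,\qquad N_1=\lceil 2^{\alpha n^2}\rceil,\qquad N_2=\lceil 2^{\beta n^2}\rceil,$$
$$d_2=\lceil 0.3n\rceil,\qquad d_1=n-2-d_2.$$
Let $V=[N_1]\times[N_2]$, ordered lexicographically, and call $\{i\}\times[N_2]$ \emph{block $i$}. Since $\alpha+\beta=0.173$, it suffices to color the triples of $V$ with no monochromatic clique of size $n$.

Let $\chi_{d_2}$ be the random coloring of the triples of $[N_2]$ from Section~\ref{links}. For every vertex $u=(i,a)$ and every $j\in[N_1]$ with $j>i$, choose a uniform label $\phi(u,j)\in\Omega_{d_1}$. These labels are independent of each other and of $\chi_{d_2}$. Given $u<v<w$ with $u=(i,a)$, $v=(j,b)$ and $w=(h,c)$, define
$$\chi(u,v,w)=\begin{cases}
\chi_{d_2}(a,b,c)&\hbox{if } i=j=h,\\
\hbox{blue}&\hbox{if } i=j<h,\\
\hbox{red}&\hbox{if } i<j=h,\\
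\hbox{the color of the sequence }\phi(u,j),\phi(u,h)&\hbox{if } i<j<h.
\end{cases}$$
The two middle cases give the following.

\begin{description}
\item[Property A:] Among the blocks that a red clique meets, only the last can contain more than one of its vertices.

\item[Property B:] Among the blocks that a blue clique meets, only the first can contain more than one of its vertices.
\end{description}

We first show that $\chi$ never has a red clique of size $n$. Let $K$ be a red clique that meets the blocks $i<j_1<\cdots<j_\ell$, where $\ell\ge0$, and let $u$ be its first vertex. The sequence $\phi(u,j_1),\ldots,\phi(u,j_\ell)$ is red, so $\ell\le d_1$ by Lemma~\ref{rank}. By Lemma~\ref{onelevel}, $K$ has at most $d_2+1$ vertices in its last block. Property A now gives
$$|K|\le \ell+d_2+1\le d_1+d_2+1=n-1.$$

It remains to show that $\chi$ has a blue clique of size $n$ with probability $o(1)$. For $d,m\in[0,n]$, changing $d$ by $O(1)$ changes $c_d(m)$ by $O(n)$ and $C_d(m)$ by $O(n^2)$. Hence, uniformly for $0\le m,t\le n$, Lemmas~\ref{rank} and~\ref{onelevel} give
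\begin{equation}\label{top}
\log P_{d_1}(m)\le -n^2c_{0.7}(m/n)+O(n)
\end{equation}
and, for each $t$-element set $A\subset[N_2]$,
\begin{equation}\label{bottom}
\log\Pr[A\hbox{ is a blue clique of }\chi_{d_2}]\le -n^3C_{0.3}(t/n)+O(n^2).
\end{equation}
We consider two cases, according to the number $t$ of vertices that the clique has in its first block.

\medskip

\emph{Case 1.} Suppose $t\ge0.6n$. Then $\chi_{d_2}$ has a blue clique of size $\lceil0.6n\rceil$. We have
$$0.6\beta-C_{0.3}(0.6)=0.03072-0.0315=-0.00078.$$
By (\ref{bottom}) and the union bound, such a clique exists with probability at most $2^{-0.00078n^3+O(n^2)}=o(1)$.

\medskip

\emph{Case 2.} Suppose $1\le t<0.6n$. Fix $t$, and set $\ell=n-t$, $y=t/n$ and $z=\ell/n=1-y$. A \emph{template} consists of blocks $i<j_1<\cdots<j_\ell$ and a $t$-element set $A\subset[N_2]$. There are at most $N_1^{\ell+1}N_2^t$ templates. Call a template \emph{bad} if the following hold.

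\begin{enumerate}
\item The set $A$ is a blue clique of $\chi_{d_2}$.

\item For every $u\in\{i\}\times A$, the sequence $\phi(u,j_1),\ldots,\phi(u,j_\ell)$ is blue.

\item For every $r\in[\ell]$, block $j_r$ contains some vertex $u$ for which $\phi(u,j_{r+1}),\ldots,\phi(u,j_\ell)$ is blue.
\end{enumerate}

By Property B, a blue clique of size $n$ with $t$ vertices in its first block meets exactly $\ell$ further blocks, and so it yields a bad template.

Fix a template. The event in the first condition depends only on $\chi_{d_2}$. The $t$ events in the second condition and the $\ell$ events in the third depend on the labels $\phi(u,\cdot)$ of pairwise disjoint sets of vertices $u$. So all of these events are independent. Each event in the second condition has probability $P_{d_1}(\ell)$, and the $r$th event in the third has probability at most $\min\{1,N_2P_{d_1}(\ell-r)\}$. Therefore the expected number of bad templates is at most
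\begin{equation}\label{count}
N_1^{\ell+1}N_2^t\cdot 2^{-n^3C_{0.3}(y)+O(n^2)}\cdot P_{d_1}(\ell)^t\cdot\prod_{m=0}^{\ell-1}\min\{1,N_2P_{d_1}(m)\}.
\end{equation}

By (\ref{top}), the logarithm of the $m$th factor of the last product is at most $-n^2(c_{0.7}(m/n)-\beta)_++O(n)$. The function $(c_{0.7}(x)-\beta)_+$ is 1-Lipschitz, so replacing the sum over $m$ by an integral introduces an error of $O(n^2)$. Thus (\ref{count}) is at most $2^{E(y)n^3+O(n^2)}$, where
$$E(y)=\alpha z+\beta y-C_{0.3}(y)-y\,c_{0.7}(z)-\int_0^z(c_{0.7}(x)-\beta)_+\,dx.$$

\begin{claim}\label{negative}
For all $0\le y\le0.6$, we have $E(y)<-0.00003$.
\end{claim}

\begin{proof}
Since $\beta=0.32^2/2$, we have $c_{0.7}(x)\le\beta$ exactly when $x\le0.32$. As $z\ge0.4$, it follows that
$$\int_0^z(c_{0.7}(x)-\beta)_+\,dx=C_{0.7}(z)-\beta z+W,\qquad\hbox{where}\qquad W=\int_0^{0.32}\Big(\beta-\frac{x^2}{2}\Big)dx=\frac{0.32^3}{3}.$$
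The term $W$ measures the waste described at the start of this section. Using $z-0.7=0.3-y$ and
$$\frac{y^3}{6}+\frac{yz^2}{2}+\frac{z^3}{6}=\frac16-\frac{y^2z}{2},$$
we obtain
$$C_{0.3}(y)+y\,c_{0.7}(z)+C_{0.7}(z)=\frac16-\frac{y^2z}{2}-\frac{(y-0.3)_+^3}{6}-\frac{(0.3-y)_+^2(0.3+2y)}{6}.$$
Hence $E(y)=\alpha+\beta-\frac16-W+g(y)$, where
$$g(y)=y\Big(\frac{y(1-y)}{2}-\alpha\Big)+\frac{(y-0.3)_+^3}{6}+\frac{(0.3-y)_+^2(0.3+2y)}{6}.$$
Now
$$\alpha+\beta-\frac16-W=\frac{0.519-0.5-0.032768}{3}<-0.00458,$$
so it is enough to show that $g(y)\le0.00455$.

If $0\le y\le0.3$, then $y(1-y)/2\le0.105<\alpha$. Also $(0.3-y)^2(0.3+2y)\le0.3^3$, by the inequality of arithmetic and geometric means. So $g(y)\le 0.027/6=0.0045$.

If $0.3\le y\le0.6$, then expanding and completing the square gives
$$g(y)=-\frac{y^3}{3}+0.35y^2-0.0768y-0.0045=y\Big(0.015075-\frac{(y-0.525)^2}{3}\Big)-0.0045.$$
This is at most $0.6\cdot0.015075-0.0045=0.004545$.
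\end{proof}

By Claim~\ref{negative}, the probability that there is a bad template for some $t<0.6n$ is at most $n\,2^{-0.00003n^3+O(n^2)}=o(1)$.

\medskip

The two cases show that, for large $n$, some outcome of $\chi$ has no blue clique of size $n$. It has no red clique of size $n$ either, and therefore $r_3(n,n)>N_1N_2\ge2^{0.173n^2}$. \qed

\medskip

A union bound over the cliques themselves could not have worked. For $m\le n$, the probability that $m$ independent uniform elements of $\Omega_{d_1}$ form a blue sequence is at least $2^{-m^2/2-O(n)}$. Indeed, with probability at least $2^{-O(m)}$ all of the $x_j$ have first coordinate 1. The system $x_i\cdot y_j=1$ for $i\le j$ is then solvable, and so $y_j$ satisfies it with probability at least $2^{-j}$. It follows that $n$ vertices in distinct blocks form a blue clique with probability at least $2^{-n^3/6-O(n^2)}$, and the expected number of blue cliques of size $n$ in $\chi$ is at least $2^{(0.173-1/6)n^3-O(n^2)}$.

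\begin{thebibliography}{99}

\bibitem{Br} D. Brada\v c, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CFS13} D. Conlon, J. Fox, B. Sudakov, An improved bound for the stepping-up lemma, \emph{Discrete Appl. Math.} \textbf{161} (2013), 1191--1196.

\bibitem{CFS} D. Conlon, J. Fox, B. Sudakov, Hypergraph Ramsey numbers, \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 247--266.

\bibitem{DHLW} L. Du, X. Hu, R. Liu, G. Wang, A double-exponential lower bound for $r_4(5,n)$, arXiv:2604.23986.

\bibitem{E47} P. Erd\H os, Some remarks on the theory of graphs, \emph{Bull. Amer. Math. Soc.} \textbf{53} (1947), 292--294.

\bibitem{EHR} P. Erd\H os, A. Hajnal, R. Rado, Partition relations for cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} \textbf{16} (1965), 93--196.

\bibitem{ER} P. Erd\H os, R. Rado, Combinatorial theorems on classifications of subsets of a given set, \emph{Proc. Lond. Math. Soc.} (3) \textbf{2} (1952), 417--439.

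\bibitem{FLLN} C. Fan, M. Li, Q. Lin, B. Ning, An improved double-exponential lower bound for $r_4(5,n)$, arXiv:2605.04105.

\bibitem{FH} J. Fox, X. He, Independent sets in hypergraphs with a forbidden link, \emph{Proc. Lond. Math. Soc.} \textbf{123} (2021), 384--409.

\bibitem{GRS} R. L. Graham, B. L. Rothschild, J. H. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley, New York, 1990.

\bibitem{MSX} J. Ma, W. Shen, S. Xie, An exponential improvement for Ramsey lower bounds, arXiv:2507.12926.

\bibitem{MS} D. Mubayi, A. Suk, Constructions in Ramsey theory, \emph{J. Lond. Math. Soc.} \textbf{97} (2018), 247--257.

\bibitem{MP} E. Mulrenin, C. Pohoata, On some off-diagonal hypergraph Ramsey problems, arXiv:2611.32594.

\end{thebibliography}

\end{document}
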